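# Stable weak detonations for the Navier–Stokes equations of reacting flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the compressible Navier–Stokes equations of a reacting ideal gas have weak (undercompressive) detonation waves that are nonlinearly asymptotically stable in one, two and three dimensions. No spectral hypothesis is made. The reaction rate is taken large, and there are two regimes: arbitrary heat release with nearly equal diffusivities of heat and reactant, and arbitrary transport coefficients with large heat release. In the first regime we also solve the one-dimensional ignition problem. A localized spark develops into two diverging weak detonations enclosing two rarefaction waves, and the selected speed exceeds the Chapman–Jouguet speed.

## Section 1. Introduction

An ideal gas undergoing a one-step exothermic reaction is governed, for $x\in\mathbb R^d$, by

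$$
\begin{aligned}
\rho_t+\operatorname{div}(\rho u)&=0,\\
\rho(u_t+u\cdot\nabla u)+\nabla p&=\mathcal Au,\\
\rho(T_t+u\cdot\nabla T)+p\operatorname{div}u&=\kappa\Delta T+\Psi+kq\rho\varphi(T)z,\\
\rho(z_t+u\cdot\nabla z)&=\beta\kappa\Delta z-k\rho\varphi(T)z .
\end{aligned}\tag{1.1}
$$

Here $\rho,u,T,z$ are density, velocity, temperature and mass fraction of reactant. The specific heat at constant volume is one, and $p=R\rho T$ with $R=\gamma-1$. The viscous terms are
$$\mathcal Au=\mu\Delta u+(\mu+\mu')\nabla\operatorname{div}u,\qquad \Psi=\tfrac\mu2|\nabla u+\nabla u^t|^2+\mu'(\operatorname{div}u)^2 .$$
The constants $k$ and $q$ are the reaction rate and heat release, $\beta$ is the ratio of the diffusivities of reactant and heat, and $\varphi$ is the ignition function.

A detonation is a compressive traveling wave that burns the gas it crosses. It is *strong* if the flow relative to the wave is subsonic behind, and *weak* if that flow is supersonic on both sides. The borderline Chapman–Jouguet (CJ) wave is the slowest. For a one-step reaction, the classical inviscid theory discards weak detonations and predicts that an unsupported wave runs at the CJ speed [CF, FD]. Yet weak detonation profiles of (1.1) exist for suitable parameters [G, W], though not in the slow-reaction limit [GS], and the computations of [CMR] suggest that they can be stable.

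Lyng and Zumbrun [LZ1] took up this question for Majda's model [M], in which gas dynamics is replaced by a scalar conservation law. They showed that the number of unstable eigenvalues of a nondegenerate weak or strong detonation is even, and they named stability for the full system as an important open problem. They also described, in the model, the *CJ shift*: when a weak detonation exists, it replaces the CJ wave in the ignition problem.

For Majda's model, spectral stability was later shown to imply nonlinear stability [LRTZ], and was checked numerically for weak detonations in [HHLZ]. Stability of weak detonations for the related Rosales–Majda model was proved by Szepessy [Sz] and Liu and Yu [LY]. For (1.1), the stability theory has concerned strong detonations. It gives necessary conditions [LZ2, JLW], a reduction to the inviscid problem [Z], and one-dimensional nonlinear stability at small amplitude or under an Evans function hypothesis [TT, TZ]. We know of no earlier stability theorem for a weak detonation of (1.1), and of no unconditional one for a detonation of (1.1) with large heat release.

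Here we prove both stability and the CJ shift for (1.1) itself, when $k$ is large. Theorem 2.1 gives weak detonations that are nonlinearly asymptotically stable in $\mathbb R^d$ for $d\le3$. Their pressure ratio may be arbitrarily large. Theorem 2.2 shows that these waves emerge from large, localized initial data.

For large $k$ the wave outruns sound, and the gas burns at nearly constant volume. In the frame of the wave every gas-dynamical signal travels backward, so an exponential weight damps all of them. What remains is a small perturbation of a scalar Sturm–Liouville problem. The weight ignores the burned gas, which is controlled by a separate entropy estimate.

Several of the tools are borrowed. Exponential weights go back to Sattinger [Sat]. Their combination with an unweighted estimate appears in [PW] and, for combustion fronts, in [GLS, GLY]. The transverse phase follows [Kap]. The burned-gas estimate adapts [MN, K, KMN], and the barrier and Lyapunov arguments of Section 7 adapt [FM].

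**Discussion and open problems.** Our thresholds are not explicit. The regime is one in which reaction is fast compared with molecular transport, unlike ordinary gaseous detonation. We do not treat weak detonations close to the CJ speed, or ignition in more than one dimension. Some restriction on $(\beta,q)$ is to be expected, since the limiting reaction–diffusion system has thermal-diffusive instabilities at high activation energy [Siv].

**Plan of the paper.** Section 2 states the results, and Section 3 constructs the profiles. Sections 4 and 5 contain the weighted and unweighted estimates, which are combined in Section 6. Section 7 treats the ignition problem.

## Section 2. The fast-reaction scaling

**Hypotheses.** We assume $\gamma>1$, $\mu>0$, $2\mu+\mu'>0$ and $\kappa,\beta>0$. The function $\varphi$ is smooth and nondecreasing, zero for $T\le T_i$ and positive for $T>T_i$. The unburned state is $U_+=(\rho,u,T,z)=(1,0,T_+,1)$, and
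$$0<T_+<T_i<T_b:=T_++q .$$
We consider two regimes.

**(A)** The heat release $q$ is arbitrary and $|\beta-1|$ is sufficiently small. We put $\beta_0=1$.

**(B)** The ratio $\beta$ is arbitrary, $\varphi$ is bounded, $\varphi^{(j)}(T)\to0$ as $T\to\infty$ for each $j\ge1$, and $q$ is sufficiently large. We put $\beta_0=\beta$.

The thresholds depend on the remaining data but not on $k$. The standard choice $\varphi=e^{-E/(T-T_i)}$ meets the conditions in (B) for every $E>0$.

**Rescaling.** Multiply $t$ by $kq$ and $x$ by $(kq/\kappa)^{1/2}$, and write $\mu,\mu'$ for $\mu/\kappa,\mu'/\kappa$. Set
$$\varepsilon=(kq\kappa)^{-1/2},\qquad \alpha=1/q,\qquad \nu=2\mu+\mu',\qquad D_t=\partial_t+\varepsilon u\cdot\nabla .$$
Then (1.1) becomes

$$
\begin{aligned}
D_t\rho+\varepsilon\rho\operatorname{div}u&=0,&
\rho D_tT+\varepsilon p\operatorname{div}u&=\Delta T+\Psi+\rho\varphi(T)z,\\
\rho D_tu+\varepsilon\nabla p&=\mathcal Au,&
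\rho D_tz&=\beta\Delta z-\alpha\rho\varphi(T)z,
\end{aligned}\tag{2.1}
$$

which we abbreviate as $U_t=\mathcal N(U)$. A speed $s$ in (2.1) is the physical speed $s/\varepsilon$. The variable $H=z+\alpha(T-T_+)$ satisfies

$$\rho D_tH+\alpha\varepsilon p\operatorname{div}u=\beta\Delta H+\alpha(1-\beta)\Delta T+\alpha\Psi. \tag{2.2}$$

The coefficient $\alpha(1-\beta)$ is small in both regimes.

**Theorem 2.1.** *In either regime there are $\varepsilon_0,\eta>0$ such that the following hold for $0<\varepsilon\le\varepsilon_0$.*

*(i) System (2.1) has a smooth traveling wave $\bar U(x_1-st)$ with $\bar U(+\infty)=U_+$ and $\bar U(-\infty)=U_-=(\rho_-,u_-e_1,T_-,0)$. The speed $s$ lies between positive constants independent of $\varepsilon$, and $U_-=(1,0,T_b,0)+O(\varepsilon)$. The wave is a weak detonation:*
$$\rho_->1,\qquad u_->0,\qquad s/\varepsilon-u_\pm>(\gamma RT_\pm)^{1/2}.$$

*(ii) Let $d\in\{1,2,3\}$. If*
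$$E_0:=\|(1+e^{\eta x_1})(U(\cdot,0)-\bar U)\|_{H^6(\mathbb R^d)}$$
*is sufficiently small, then the solution is global, and $|U(x,t)-\bar U(x_1-st)|\le CE_0$ for all $x$ and $t\geq 0$. Moreover,*
$$\sup_x|U(x,t)-\bar U(x_1-st-h_\infty)|\to0\qquad(t\to\infty)$$
*for a constant $h_\infty$, which is zero if $d\ge2$.*

For $d=1$, let $\mathsf R$ reverse the sign of $u$. Let $U^r(x/\varepsilon t)$ be the solution of the Riemann problem for the nonreacting Euler equations with left state $\mathsf RU_-$ and right state $U_-$. Since $u_->0$, it consists of two rarefaction waves.

**Theorem 2.2.** *Let $d=1$, in regime (A). For each $T_1\in(T_i,T_b)$ there is $L_1>0$ with the following property. Let $T_0\ge T_+$ be smooth, equal to $T_+$ outside a compact set, and at least $T_1$ on an interval of length $L_1$. If $\varepsilon>0$, $|\beta-1|$ and*
$$\|\cosh(\eta x)\,\big(U(\cdot,0)-(1,0,T_0,1)\big)\|_{H^6}$$
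*are sufficiently small, depending on $T_0$, then the solution of (2.1) is global. There are constants $x_\pm$ such that*
$$U(x,t)-U^r(x/\varepsilon t)-\big[\bar U(x-st-x_+)-U_-\big]-\mathsf R\big[\bar U(-x-st-x_-)-U_-\big]\to0$$
*uniformly in $x$ as $t\to\infty$.*

The physical speed of these fronts is of order $\sqrt k$, whereas the CJ speed does not depend on $k$. The physical energy of the spark is $O(k^{-1/2})$.

**Conventions.** We write $x=(x_1,y)$ and $\pi=(\varepsilon,\beta-\beta_0)$, and $\xi$ denotes the coordinate normal to the front. We set
$$\|w\|_j=\|w\|_{H^j},\qquad \|w\|_{j,\eta}=\|e^{\eta\xi}w\|_j,\qquad |w|_j=\sum_{|i|\le j}|\partial^iw| ,$$
and $L^2_\eta$, $H^j_\eta$ are the corresponding weighted spaces. Constants $C_*$ are independent of $q$ in regime (B). Constants $C$ and $\theta>0$ may depend on $q$. None of them depends on $\pi$.

System (2.1) is symmetric hyperbolic–parabolic. Data that differ from a smooth background by an $H^5$ function, with $\rho$ and $T$ bounded away from zero, therefore give a unique local solution, with lifespan depending only on these bounds [K, MN]. Higher regularity and exponential weights persist by the linear energy estimates. It thus suffices to prove a priori bounds, and we may do so for smooth data.

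## Section 3. Existence of profiles

**The reduced front.** At $\pi=0$ the states with $\rho=1$, $u=0$ are invariant, and their traveling waves solve

$$T''+cT'+\varphi(T)z=0,\qquad \beta_0z''+cz'=\alpha\varphi(T)z. \tag{3.1}$$

By [BNS], for every $\beta_0>0$ there is a solution with $c>0$ in which $T$ decreases from $T_b$ to $T_+$ and $z$ increases from $0$ to $1$. Denote it by $U^0=(1,0,T^0,z^0)$, normalized by $T^0(0)=T_i$.

We compare $U^0$ with a scalar *model front* $T_*$, which satisfies
$$T_*''+c_*T_*'+f(T_*)=0,\qquad T_*'<0,\qquad T_*(0)=T_i .$$
Write $P=f'(T_*)$. In regime (A) we have $H^0\equiv1$, so we may take
$$T_*=T^0,\qquad c_*=c,\qquad f(T)=\alpha\varphi(T)(T_b-T).$$
In regime (B) we take $f=\varphi$ and use the next lemma.

**Lemma 3.1.** *In regime (B), every sequence $q\to\infty$ has a subsequence along which $c\to c_*>0$ and $T^0\to T_*$ in $C^\infty_{\rm loc}$, where $T_*$ is a model front with $T_*(-\infty)=\infty$. The derivatives of positive order of $T^0$ are uniformly bounded, and those of $H^0$ are $O(\alpha)$. Finally, $\varphi'(T^0)z^0-\alpha\varphi(T^0)\to P$ uniformly on $\mathbb R$, with all derivatives.*

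**Proof.** Drop the superscripts. Integrating (3.1) from $-\infty$ gives
$$0<-T'\le\|\varphi\|_\infty/c,\qquad 0<z'\le\alpha\|\varphi\|_\infty/c .$$
Since $T'(0)=-c(T_i-T_+)$, the speed $c$ is bounded above.

For a lower bound, put $X=1-\alpha(T-T_+)$ and $b=\max(1,\beta)$. Then $X'+cX=\beta z'+cz$, so $(\partial_\xi+c)(bz-X)\ge0$. Hence $bz\ge X$. Integrating the first equation of (3.1) from $+\infty$ gives $-T'\le c(T-T_+)$. Multiplying that equation by $T'$ and integrating over $\{T\le T_i+1\}$, we obtain
$$\int_{T_i}^{T_i+1}\varphi(T)z\,dT\le\tfrac12c^2(T_i+1-T_+)^2 .$$
For small $\alpha$ we have $z\ge1/(2b)$ in this integral. So $c$ is bounded below.

Differentiating (3.1) now gives the derivative bounds. For $\xi\ge0$ we have $1-z=\beta z'/c=O(\alpha)$, so $z\to1$ locally uniformly, and we may pass to the limit along a subsequence. The limit is strictly decreasing, because $T_*'\le0$ is a nontrivial solution of a linear second-order equation. It cannot have a finite limit at $-\infty$, since $\varphi>0$ above $T_i$.

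The last assertion holds on compact sets by local convergence. For $\xi\ge0$ both sides vanish. For large negative $\xi$ both are small, because $T^0$ and $T_*$ are large there. ∎

It suffices to prove Theorem 2.1 in regime (B) for large $q$ in such a subsequence. We fix the subsequence.

Next fix $\eta>0$ with $4\eta<c_*\min(1,\nu^{-1},\beta_0^{-1})$. We take it so small that $c_*\partial_1+\mathcal A$ is strictly dissipative with every weight $e^{\eta'\xi}$, $0<\eta'\le\eta$. This is possible because conjugation by the weight changes the symmetric part of this operator by $-c_*\eta'+O(\eta'^2)$. In regime (A) we also require $4\eta$ to be less than the decay rate of $z^0$ at $-\infty$.

**The scalar operator.** Let $L=\partial_\xi^2+c_*\partial_\xi+P$, and define the bounded functional
$$\ell(w)=\int e^{c_*\xi}T_*'w\,d\xi\Big/\int e^{c_*\xi}(T_*')^2d\xi\qquad\text{on }L^2_\eta(\mathbb R).$$
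For a vector $W$ we write $\ell(W)=\ell(W_T)$.

**Lemma 3.2.** *The operator $M=L-T_*'\ell$ generates an exponentially decaying analytic semigroup on $L^2_\eta(\mathbb R)$.*

**Proof.** This is Sattinger's argument [Sat]. The limits $P_\pm$ are nonpositive, so the essential spectrum of $L$ lies in $\operatorname{Re}\lambda\le\eta^2-c_*\eta<0$ [He].

To the right of this line, the roots of $m^2+c_*m+P_\pm=\lambda$ have real parts less than $-c_*/2$ and greater than $-\eta$, respectively. Any eigenfunction $w$ therefore has $e^{c_*\xi/2}w\in L^2$. So $\lambda$ is an eigenvalue of the self-adjoint operator $\partial_\xi^2-c_*^2/4+P$. This operator annihilates $e^{c_*\xi/2}T_*'$, which has one sign. Hence $0$ is its largest eigenvalue and is simple.

Finally, $\ell L=0$ and $\ell(T_*')=1$. Thus $M=L$ on $\ker\ell$, and $MT_*'=-T_*'$. ∎

**The linearized operator.** Use the variables $(\rho,u,H,T)$, and let $e_T$ be the last coordinate vector. For a traveling wave $\bar U$ of speed $s$, let $\mathbf L$ be the linearization of $s\partial_1+\mathcal N$ at $\bar U$. Let $\mathbf L_1$ be its restriction to functions of $\xi$, so that $\mathbf L_1\bar U'=0$. Define the triangular operator

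$$
\mathbf L_*W=c_*\partial_1W+\Big(0,\ \mathcal AW_u,\ \beta_0\Delta W_H,\ (\Delta+P)W_T-(T^0)''W_\rho+\varphi(T^0)W_H\Big).
$$

Its coefficients and their derivatives are bounded by constants $C_*$. Call $\bar U$ *$\delta$-close* if the coefficients of $\mathbf L-\mathbf L_*$ are at most $\delta$ in $C^7(\mathbb R)$ and $\|\bar U'-T_*'e_T\|_{8,\eta}\le\delta$.

For $\pi=0$ and $\bar U=U^0$, equations (2.1) and (2.2) give
$$
\begin{aligned}
(\mathbf L-\mathbf L_*)W=(c-c_*)\partial_1W+\Big(&0,\ 0,\ \alpha(1-\beta_0)\Delta W_T+c(H^0)'W_\rho,\\
&\big(\varphi'(T^0)z^0-\alpha\varphi(T^0)-P\big)W_T\Big).
\end{aligned}
$$
So $U^0$ is $0$-close in regime (A). In regime (B), by Lemma 3.1 and dominated convergence, it is $\delta$-close for any given $\delta$ once $q$ is large.

**Lemma 3.3.** *If $\bar U$ is $\delta$-close with $\delta\le1/C_*$, there is a functional $\Pi$ on $L^2_\eta(\mathbb R)$ with $\|\Pi\|\le C_*$, $\Pi\mathbf L_1=0$ and $\Pi\bar U'=1$.*

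**Proof.** Regard $\mathbf M=\mathbf L_1-\bar U'\ell$ as a map into $L^2_\eta$, with the density in $H^1_\eta$ and the other components in $H^2_\eta$. It differs by $O(\delta)$ from $\mathbf L_*-T_*'e_T\ell$. The latter is triangular, and its diagonal entries are invertible by the Fourier transform and Lemma 3.2. So $\mathbf M$ is invertible.

Since $\mathbf M\bar U'=-\ell(\bar U')\bar U'$, we have
$$\mathbf M^{-1}\bar U'=-\bar U'/\ell(\bar U'),\qquad \mathbf M^{-1}\mathbf L_1W=W-\ell(W)\bar U'/\ell(\bar U').$$
Take $\Pi=-\ell\mathbf M^{-1}$. ∎

**Proposition 3.4.** *Suppose $U^0$ is $\delta/2$-close, with $\delta$ as in Lemma 3.3. For small $\pi$ there is a $\delta$-close traveling wave $\bar U$, and $(s,\bar U)\to(c,U^0)$ as $\pi\to0$. For some $\eta_0\in(0,\eta/2]$ and every $j$,*
$$|\bar U-U_+|_j\le Ce^{-3\eta\xi}\ \ (\xi\ge0),\qquad |\bar U-U_-|_j\le Ce^{3\eta_0\xi}\ \ (\xi\le0).\tag{3.2}$$
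*In regime (A), $\eta_0$ may be replaced by $\eta$ in (3.2). Theorem 2.1(i) holds.*

**Proof.** Integrating the conservation laws from $U_+$ gives $\rho=s/(s-\varepsilon u)$ and

$$
\begin{aligned}
\nu u'&=-su+\varepsilon(p-p_+),\\
T'+q\beta z'&=-s\big(T-T_++q(z-1)+\tfrac12u^2\big)+\varepsilon pu-\nu uu',\\
\beta z''&=-sz'+\alpha\rho\varphi(T)z .
\end{aligned}\tag{3.3}
$$

At $\varepsilon=0$ the rest point $(u,T,z,z')=(0,T_b,0,0)$ has eigenvalues $-s/\nu$, $-s$, and the two roots of $\beta m^2+sm=\alpha\varphi(T_b)$. So it persists as a hyperbolic rest point $U_-$, with $z=0$ and a one-dimensional unstable manifold. Let $\tilde U(\xi;s,\pi)$ be the branch of this manifold near $U^0$, normalized by $T(0)=T_i$.

Where $T<T_i$, the quantity $\zeta=z+\beta z'/s$ is constant. Its value at $\xi=1$ is a smooth function $\zeta(s,\pi)$, with $\zeta(c,0)=1$. If $\zeta=1$, the orbit continues in a three-dimensional system for which $U_+$ is attracting, with eigenvalues near $-c/\nu$, $-c$ and $-c/\beta_0$. Being close to $U^0$, it then stays in $\{T<T_i\}$ and converges to $U_+$.

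We claim that $\partial_s\zeta(c,0)\ne0$. The function $w=\partial_s\tilde U(\cdot\,;c,0)$ is bounded as $\xi\to-\infty$ and solves $\mathbf L_1w=-(U^0)'$. For $\pi=0$ and $\xi\ge1$ we have $u=0$ and
$$\beta_0z'+sz=s\zeta,\qquad T'+s(T-T_+)=sq(1-\zeta).$$
If $\partial_s\zeta=0$, these equations show that $w\in H^2_\eta$. Then $0=\Pi\mathbf L_1w=-1$, a contradiction.

The implicit function theorem now gives $s(\pi)$. The stable and unstable manifold theorems give (3.2) and the convergence to $U^0$. Hence $\bar U$ is $\delta$-close for small $\pi$. Finally, $su_-=\varepsilon(p_--p_+)$ and $p_--p_+=Rq+O(\varepsilon)$, which yields the remaining claims of Theorem 2.1(i). ∎

**Remark 3.5.** The function $\zeta-1$ is the analogue of the Melnikov separation function of [LZ1], where the stability index is computed from its $s$-derivative. Here the implication is reversed: spectral information gives transversality.

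## Section 4. Stability analysis near the front

**The perturbation equations.** Write
$$U(x,t)=\bar U(\xi)+W(\xi,y,t),\qquad \xi=x_1-st-h(y,t),$$
where the phase is defined by

$$h_t=\Delta h-\ell(W),\qquad h(\cdot,0)=0. \tag{4.1}$$

Given $U$, this is a semilinear heat equation, locally solvable in $H^7$, because the shift can be moved onto the kernel of $\ell$. When $d=1$, $h$ is a scalar and $\nabla h=0$.

The change of variables replaces $\nabla_y$ by $\nabla_y-\nabla h\,\partial_1$, and $\partial_t$ by $\partial_t-(s+h_t)\partial_1$. Hence

$$W_t=\mathbf LW+h_t\bar U'-\mathbf L(h\bar U')+\mathbf Q, \tag{4.2}$$

where $\mathbf Q$ is at least quadratic in $W$, $\mathbf h:=(\nabla h,\ell(W))$ and their derivatives. Undifferentiated $h$ does not occur in $\mathbf Q$.

Let $W_{II}$ denote the components of $W$ other than $W_\rho$, and put
$$\|W\|_{Z_\eta}=\|W_\rho\|_{6,\eta}+\|W_{II}\|_{7,\eta},\qquad \mathcal D=\|W\|_{Z_\eta}^2+\|W\|_{Z_{\eta_0}}^2+\|\nabla h\|_7^2,$$
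$$\mathfrak n=\|W\|_{W^{3,\infty}}+\|W\|_{6,\eta}+\|W\|_{6,\eta_0}+\|h\|_7 .$$
A source term $G$ will be measured by
$$[G]_\eta=|\langle W_\rho,G_\rho\rangle_{6,\eta}|+\|G_{II}\|_{5,\eta}^2 .$$

**Lemma 4.1.** *For small $\mathfrak n$ and $\eta'\in\{\eta,\eta_0\}$,*
$$[\mathbf Q]_{\eta'}\le C\mathfrak n\big(\|W\|_{Z_{\eta'}}^2+\|W\|_{6,\eta}^2+\|\nabla h\|_7^2\big),\qquad \|\Pi\mathbf Q\|_{L^1_y}\le C\mathcal D .$$

**Proof.** Differentiate $\mathbf Q_\rho$ up to six times and $\mathbf Q_{II}$ up to five times. Each term is a bounded coefficient times at least two factors, each a derivative of $W$ or of $\mathbf h$. A term with no $W$-factor carries a derivative of $\bar U$, which lies in $L^2_{\eta'}$.

The $W$-factors have total order at most seven. So all but the highest have order at most three, and are $O(\mathfrak n)$ in $L^\infty$. Also $\mathbf h=O(\mathfrak n)$ in $H^6(\mathbb R^{d-1})\subset W^{4,\infty}$.

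If every $\mathbf h$-factor has order at most four, put the highest $W$-factor in weighted $L^2$ and the rest in $L^\infty$. If some $\mathbf h$-factor has order five or more, the other factors have order at most three. Put that factor in $L^2_y$, and one $W$-factor in $L^\infty_yL^2_{\eta'}$. Order seven occurs only on $\nabla h$. If there is no $W$-factor, put the highest $\mathbf h$-factor in $L^2_y$.

This covers all terms except those with seven derivatives on $W_\rho$. These occur only in $\mathbf Q_\rho$, as transport terms $\mathbf a\cdot\nabla\partial^iW_\rho$ with $\mathbf a=O(\mathfrak n)$ in $W^{1,\infty}$. One integration by parts bounds their contribution.

For the second estimate, use $|\Pi\mathbf Q|\le C\|\mathbf Q(\cdot,y)\|_{L^2_\eta}$ and put two factors in $L^2_y$. If both are $W$-factors, split the weight as $e^{\eta_0\xi}e^{(\eta-\eta_0)\xi}$, and note that $\eta_0\le\eta-\eta_0\le\eta$. ∎

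**Proposition 4.2.** *Let $\delta\le1/C_*$ be small, and let $\pi$ and $\mathfrak n$ be sufficiently small, depending on $q$. There are quadratic functionals*
$$\mathcal E_\eta\simeq\|W\|_{6,\eta}^2,\qquad \mathcal E\simeq\|W\|_{6,\eta}^2+\|W\|_{6,\eta_0}^2+\|h\|_7^2$$
*such that*

$$\dot{\mathcal E}_\eta+\tfrac12\|W\|_{Z_\eta}^2\le(C_*\delta+C\mathfrak n)\|\nabla h\|_7^2, \tag{4.3}$$

$$\dot{\mathcal E}+\theta\mathcal D\le0. \tag{4.4}$$

*If a source $G$ is added to (4.2), then (4.3) holds with $C_*[G]_\eta$ added on the right. When $d=1$, only the first two terms of $\mathfrak n$ are needed for (4.3).*

**Proof.** *Step 1: the model system.* Consider

$$W_t=\mathbf L_*W-\ell(W)T_*'e_T+\mathbf G. \tag{4.5}$$

By the choice of $\eta$, the weighted $H^6$ energy estimates for the first three rows dissipate $\|W_\rho\|_{6,\eta}^2$ and $\|(W_u,W_H)\|_{7,\eta}^2$.

The last row has the form $w_t=Mw+\Delta_yw+G_1$, where $G_1$ includes the coupling to $W_\rho$ and $W_H$. By Lemma 3.2, the quadratic form
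$$\mathcal Q(w)=\iint_0^\infty\|e^{rM}w(\cdot,y)\|_{L^2_\eta(\mathbb R)}^2\,dr\,dy$$
is bounded by $C_*\|w\|_{0,\eta}^2$. Since $\Delta_y$ commutes with $M$,
$$\dot{\mathcal Q}+\tfrac12\|w\|_{0,\eta}^2\le C_*\|G_1\|_{0,\eta}^2 .$$
The usual parabolic estimate gives
$$\tfrac d{dt}\|w\|_{6,\eta}^2+\tfrac12\|w\|_{7,\eta}^2\le C_*\big(\|w\|_{0,\eta}^2+\|G_1\|_{5,\eta}^2\big).$$
Add to this a large multiple of the estimate for $\mathcal Q$, and then a larger multiple of the estimates for the first three rows. We obtain a functional $\mathcal E_\eta$ with

$$\dot{\mathcal E}_\eta+\|W\|_{Z_\eta}^2\le C_*[\mathbf G]_\eta. \tag{4.6}$$

*Step 2: proof of (4.3).* By (4.1), equation (4.2) is (4.5) with
$$\mathbf G=(\mathbf L-\mathbf L_*)W+h_t(\bar U'-T_*'e_T)+\big(\Delta h\,T_*'e_T-\mathbf L(h\bar U')\big)+\mathbf Q .$$
We have $\mathbf L(h\bar U')=[\mathbf L,h]\bar U'$ and $[\mathbf L_*,h]T_*'e_T=\Delta h\,T_*'e_T$. By $\delta$-closeness, the first three terms therefore contribute at most
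$$C_*\delta\big(\|W\|_{Z_\eta}^2+\|\nabla h\|_7^2\big)$$
to $[\mathbf G]_\eta$. Here the density transport term is again integrated by parts. Lemma 4.1 and (4.6) now give (4.3), and the two assertions after (4.4).

*Step 3: the phase.* From (4.1),
$$\tfrac d{dt}\|\nabla h\|_6^2+\|\nabla^2h\|_6^2\le C_*\|W\|_{6,\eta}^2 .$$
To estimate $h$ itself, put $g=h-\Pi W$. By Lemma 3.3,

$$g_t=\Pi\mathbf L(h\bar U')-\Pi\mathbf LW-\Pi\mathbf Q. \tag{4.7}$$

The first term on the right equals $\sum a_{ij}\partial_i\partial_jh+b\cdot\nabla h$, with constant coefficients $a_{ij}=\delta_{ij}+O(\delta)$ and $b=O(\delta)$. Since $\Pi\mathbf L_1=0$, the second is a divergence $\operatorname{div}_yJ$ with $\|J\|_0\le C_*\|W\|_{1,\eta}$.

Multiply (4.7) by $g$, and use $\int h\,b\cdot\nabla h=0$ and $\|g\|_\infty\le C\mathfrak n$. With $\mathcal E_h=\|g\|_0^2+\|\nabla h\|_6^2$, this gives

$$\dot{\mathcal E}_h+C_*^{-1}\|\nabla h\|_7^2\le C_*\|W\|_{Z_\eta}^2+C\mathfrak n\mathcal D. \tag{4.8}$$

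*Step 4: the weight $\eta_0$.* In regime (B) the reaction zone is long, and $\eta_0$ is much smaller than $\eta$. Use the variables $(\rho,u,T,z)$. Up to $O(|\pi|)$, the limit of $\mathbf L$ at $-\infty$ is
$$c\,\partial_1W+\big(0,\ \mathcal AW_u,\ \Delta W_T+\varphi(T_b)W_z,\ \beta_0\Delta W_z-\alpha\varphi(T_b)W_z\big).$$
This operator is triangular with strictly dissipative diagonal in the weight $\eta_0$. It therefore satisfies an estimate like (4.6), with constants $C$.

The coefficients of $\mathbf L$ are as close as we like to their limits on $\{\xi\le-\xi_0\}$, for $\xi_0$ large. On $\{\xi\ge-\xi_0\}$ we have $e^{\eta_0\xi}\le Ce^{\eta\xi}$. For small $\pi$ and $\mathfrak n$ we thus obtain $\mathcal E_{\eta_0}\simeq\|W\|_{6,\eta_0}^2$ with

$$\dot{\mathcal E}_{\eta_0}+\tfrac12\|W\|_{Z_{\eta_0}}^2\le C\big(\|W\|_{Z_\eta}^2+\|\nabla h\|_7^2\big). \tag{4.9}$$

Finally, set $\mathcal E=\mathcal E_\eta+\theta_1\mathcal E_h+\theta_2\mathcal E_{\eta_0}$. Choose first $\theta_1$ and then $\delta$ small in terms of $C_*$. Then choose $\theta_2$, and lastly $\mathfrak n$, small in terms of $C$. Estimates (4.3), (4.8) and (4.9) give (4.4). ∎

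## Section 5. Stability analysis in the burned gas

Put $\Theta=T+qz$. We study states $B=(\rho,u,\Theta,z)$ near $(1,0,T_b,0)$ that solve (2.1) with a source $F$, and with $\varphi$ replaced by $K\varphi$:

$$
\begin{aligned}
D_t\rho+\varepsilon\rho\operatorname{div}u&=F_\rho,\\
D_tu+\varepsilon\rho^{-1}\nabla(R\rho\Theta)&=S_u:=\rho^{-1}\big(\mathcal Au+\varepsilon qR\nabla(\rho z)\big)+F_u,\\
D_t\Theta+\varepsilon R\Theta\operatorname{div}u&=S_\Theta:=\rho^{-1}\big(\Delta\Theta+q(\beta-1)\Delta z+\Psi\big)+\varepsilon qRz\operatorname{div}u+F_\Theta,\\
D_tz+K\alpha\varphi(\Theta-qz)z&=\beta\rho^{-1}\Delta z+F_z .
\end{aligned}\tag{5.1}
$$

In this section $\varepsilon\in(0,1]$ and $K\ge1$ are free parameters, and all constants are independent of them. The state $U_-$ is any burned state near $(1,0,T_b,0)$.

**The background.** We compare $B$ with one of two backgrounds $\tilde B$. The first is the constant $U_-$, for $d\le3$. In that case the quantities $a,\omega,\tilde G$ below are zero.

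The second, for $d=1$ and $u_->0$, is a smoothing of $U^r$ as in [KMN]. The Riemann invariants and characteristic speeds are
$$r_\pm=u\pm\frac2R(\gamma R\Theta)^{1/2},\qquad \lambda_\pm=\tfrac14\big((\gamma+1)r_\pm+(3-\gamma)r_\mp\big).$$
Each invariant increases by $2u_-$ from its value $r^L_\pm$ at $\mathsf RU_-$ to its value $r^R_\pm$ at $U_-$. Put
$$a=\frac{u_-}\varepsilon,\qquad l=\frac1{\varepsilon u_-},\qquad \omega(t)=\frac{\varepsilon u_-^2}{1+\varepsilon^2u_-^2t},$$
and solve
$$\partial_tr_++\varepsilon\lambda_+(r_+,r_-^R)\partial_xr_+=0,\qquad \partial_tr_-+\varepsilon\lambda_-(r_+^L,r_-)\partial_xr_-=0,$$
with data $r_\pm=r_\pm^L+u_-(1+\tanh(x/l))$. Let $\tilde B$ have these invariants, the entropy of $U_-$, and $z=0$. Let $\tilde G$ be its residual in the Euler equations, that is, in the left sides of the first three equations of (5.1).

**Lemma 5.1.** *For small $a$ we have $|\tilde\Theta_x|\le(R\tilde\Theta/\gamma)^{1/2}\tilde u_x$ and $\|\tilde B_x\|_{L^1}\le C$. For $j\ge1$,*
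$$\|\partial_x^j\tilde B\|_{L^\infty}+\|\partial_x^{j+1}\tilde B\|_{L^1}\le C\omega,\qquad \int_0^\infty\big(\omega^{4/3}+\|\tilde G\|_5\big)dt\le Ca^{2/3}.$$
*Moreover, $\tilde B-U^r(x/\varepsilon t)\to0$ uniformly as $t\to\infty$.*

**Proof.** Both invariants are increasing in $x$, which gives the first two claims. Each solves a Burgers equation. On the characteristic from $x_0$, put $m=\operatorname{sech}^2(x_0/l)$. The Jacobian is $J=1+\frac{\gamma+1}4\varepsilon^2u_-^2t\,m$, and induction gives
$$\partial_xr_\pm=\frac{u_-m}{lJ},\qquad |\partial_x^jr_\pm|\le\frac{Cu_-m}{l^jJ^{j+1}}\quad(j\ge2).$$
The $L^\infty$ and $L^1$ bounds follow. So does uniform convergence to the centered fans. Direct integration gives $\int\omega^{4/3}dt=3a^{2/3}$.

The residual is a combination of $\varepsilon(r_--r_-^R)\partial_xr_+$ and $\varepsilon(r_+-r_+^L)\partial_xr_-$. The two waves move in opposite directions, so
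$$|\tilde G|_5\le C\varepsilon u_-^2l^{-1}e^{-\theta(|x|+\varepsilon t)/l}.$$
Hence $\int\|\tilde G\|_5\,dt\le Cu_-^2l^{1/2}\le Ca^{3/2}$. ∎

Write $w=B-\tilde B=(\sigma,v,\tau,z)$ and $V=(v,\tau)$, and put
$$\mathcal D_b=\|\nabla V\|_5^2+\varepsilon^2\|\nabla\sigma\|_4^2+\|z\|_6^2 .$$

**Proposition 5.2.** *There are $N_0,C>0$ such that, as long as*
$$\|w\|_5+\|F\|_\infty+a+|U_--(1,0,T_b,0)|\le N_0,$$
*we have*
$$\|w(t)\|_5^2+\int_0^t\mathcal D_b\le C\Big(\|w(0)\|_5^2+a^{2/3}+\int_0^t\!\!\int|F|_5|w|_5\Big).\tag{5.2}$$

**Proof.** Let $\mathcal R=\omega^{4/3}+\|\tilde G\|_5+\int|F|_5|w|_5$, and note that $\omega\le N_0$.

*Step 1: the reactant.* The coefficient $\varphi(\Theta-qz)$ is bounded below, and its derivatives are $O(N_0)$. The factor $K$ multiplies both the damping term and its commutators. So the $H^5$ estimate gives

$$\tfrac d{dt}\|z\|_5^2+\theta\|z\|_6^2\le C\mathcal R. \tag{5.3}$$

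*Step 2: relative entropy.* With $S=\log\Theta-R\log\rho$, put
$$\mathsf e=\tfrac12\rho|v|^2+\rho\Theta-\gamma\rho\tilde\Theta-\rho\tilde\Theta(S-\tilde S)+R\tilde\rho\tilde\Theta\ \simeq\ \sigma^2+|V|^2 .$$
Since $\tilde S$ is constant, differentiation gives
$$\tfrac d{dt}\int\mathsf e+\varepsilon\int Q=\int\rho\big(v\cdot S_u+\tau\Theta^{-1}S_\Theta\big)+O\Big(\int|w|(|F_\rho|+|\tilde G|)\Big),$$
where
$$Q=\tilde u_x\big(\rho v^2+R(\mathsf e-\tfrac12\rho v^2)\big)+\rho\tilde\Theta_x\,v\,(S-\tilde S).$$
For the constant background, $Q=0$.

For the other background, put $X^2=R(\sigma/\tilde\rho)^2+(\tau/\tilde\Theta)^2$. To leading order, $\mathsf e-\frac12\rho v^2=\frac12\rho\tilde\Theta X^2$ and $|S-\tilde S|\le\gamma^{1/2}X$. By Lemma 5.1,
$$Q\ge\rho\tilde u_x\Big(v^2-(R\tilde\Theta)^{1/2}|v|X+\tfrac12R\tilde\Theta X^2-C(|v|+X)^3\Big)\ge0 .$$

Integrate the diffusion terms by parts. They give $-\theta\|\nabla V\|_0^2$. The cubic terms, including those from $\Psi$, are at most $CN_0\|\nabla V\|_0^2$. The terms containing $z$ are at most $C\|z\|_1(\|\nabla V\|_0+\omega)$. The background contributes
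$$C\int|V|\big(|\tilde B_{xx}|+|\tilde B_x|^2\big)\le C\omega\|V\|_0^{1/2}\|V_x\|_0^{1/2}.$$
By Young's inequality,

$$\tfrac d{dt}\int\mathsf e+\theta\|\nabla V\|_0^2\le C\big(\|z\|_1^2+\mathcal R\big). \tag{5.4}$$

*Step 3: derivatives.* Apply $\partial^i$, $1\le|i|\le5$, to the equations for $(\sigma,v,\tau)$. Use the symmetrizer
$$A=\operatorname{diag}\big(1,\ \rho^2/(R\Theta),\ \rho^2/(R\Theta^2)\big).$$
Its first entry is constant. So $A_t$, which is $O(N_0)$ in $L^\infty$, multiplies only $|\partial^iV|^2$. The remaining terms are bounded as follows.

- Every cubic convective term, including the commutators, carries a factor $\varepsilon$ and a derivative of $V$. Such terms are at most $CN_0\,\varepsilon\|\nabla w\|_4\|\nabla V\|_5\le CN_0\mathcal D_b$.
- The viscous commutators and the terms quadratic in $\nabla v$ from $\Psi$ contribute at most $CN_0\|\nabla V\|_5^2$.
- Convective terms containing a derivative of $\tilde B$ are at most $C\varepsilon\omega\|w\|_5\|\nabla w\|_4\le C\omega\mathcal D_b^{1/2}$.
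- The other terms of $S_u$ and $S_\Theta$ that involve $z$ or $\tilde B$ have $H^4$ norm at most $C(\|z\|_6+\omega)$. After one integration by parts they are paired with $\nabla\partial^iV$.

Hence, for any $\theta'>0$,

$$\tfrac d{dt}\sum_i\int A\,\partial^i(\sigma,V)\cdot\partial^i(\sigma,V)+\theta\|\nabla^2V\|_4^2\le(CN_0+\theta')\mathcal D_b+C_{\theta'}\big(\|z\|_6^2+\mathcal R\big). \tag{5.5}$$

*Step 4: the density.* Apart from $F$ and $\tilde G$, the function $v_t+\varepsilon R\Theta\rho^{-1}\nabla\sigma$ has $H^4$ norm at most $C(\|\nabla V\|_5+\|z\|_6+\omega)$. Likewise, $\sigma_t$ has $H^4$ norm at most $C\varepsilon(\|\nabla w\|_4+\omega)$. Therefore

$$\tfrac d{dt}\,\varepsilon\sum_{|i|\le4}\int\partial^iv\cdot\nabla\partial^i\sigma+\theta\varepsilon^2\|\nabla\sigma\|_4^2\le C\big(\|\nabla V\|_5^2+\|z\|_6^2+\mathcal R\big). \tag{5.6}$$

Add (5.4), (5.5), a small multiple of (5.6) and a large multiple of (5.3), with $\theta'$ and $N_0$ small. The resulting functional is equivalent to $\|w\|_5^2$, and its derivative is at most $-\theta\mathcal D_b+C\mathcal R$. Lemma 5.1 now gives (5.2). ∎

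## Section 6. Nonlinear stability

**Proof of Theorem 2.1(ii).** Choose $\delta$, then $q$ in regime (B), and then $\pi$, so that Propositions 3.4, 4.2 and 5.2 apply. Put
$$\bar U_h=\bar U(x_1-st-h),\qquad w=U-\bar U_h .$$
This is $W$ in the original coordinates. While $\|h\|_7$ is small, the corresponding norms of $w$ and $W$ are comparable.

The function $B=U_-+w$ solves (5.1) with $K=1$ and
$$F=\big[\mathcal N(\bar U_h+w)-\mathcal N(\bar U_h)-\mathcal N(U_-+w)\big]+\big[\mathcal N(\bar U_h)-\partial_t\bar U_h\big].$$
The first bracket vanishes if $w=0$, and also if $\bar U_h$ is replaced by $U_-$. So each of its terms contains a factor from $w$ and a factor from $\bar U_h-U_-$, possibly differentiated. By (3.2), the latter is $O(\min(1,e^{3\eta_0\xi}))$. Each term of the second bracket contains a derivative of $\bar U$ and a derivative of $h$.

The norm $\|F\|_5$ involves at most six derivatives of the density and seven of the other components. The product estimates of Lemma 4.1 therefore give
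$$\|e^{-\eta_0\xi}F\|_5\le C\mathcal D^{1/2},\qquad \|F\|_\infty\le C\mathfrak n .$$
Hence $\int|F|_5|w|_5\le C\mathcal D$.

Apply (4.4), and then (5.2) with the constant background. As long as $\mathfrak n+\|w\|_5$ is small, we obtain
$$\mathcal E(t)+\|w(t)\|_5^2+\int_0^t(\mathcal D+\mathcal D_b)\le CE_0^2 .$$
Since $H^5\subset W^{3,\infty}$, we have $\mathfrak n\le C(\mathcal E^{1/2}+\|w\|_5)$. For small $E_0$, continuity closes the estimate. The solution is thus global and satisfies the asserted uniform bound.

The functions $\|\nabla w\|_0^2$ and $\|\nabla h\|_0^2$ are integrable in time and have bounded time derivatives. So they tend to zero. Interpolation with the uniform bounds gives $\|w\|_\infty\to0$, and also $\|h\|_\infty\to0$ when $d\ge2$. When $d=1$, (4.3) shows that $\ell(W)$ decays exponentially, so $h$ converges. ∎

## Section 7. The ignition problem and the CJ shift

We now take $d=1$ in regime (A), so that $c_*=c$ and $T_*=T^0$. Fix a smooth function $\chi$ with $\chi(x)=\pm1$ for $\pm x\ge1$, and put $U_\natural=(\rho_-,u_-\chi,T_-,0)$. For front positions $X_\pm>0$, let
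$$\xi_\pm=\pm x-X_\pm,\qquad D_+=\bar U(\xi_+)-U_-,\qquad D_-=\mathsf R\big(\bar U(\xi_-)-U_-\big).$$
Define $W$ by

$$U=U_\natural+D_++D_-+W. \tag{7.1}$$

Let $W^+$ be $W$ as a function of $\xi_+$, and let $W^-$ be $\mathsf RW$ as a function of $\xi_-$. Write $X=\min X_\pm$. By (3.2),

$$|D_\pm|_j\le C\min(1,e^{3\eta\xi_\pm}). \tag{7.2}$$

**Formation of the fronts.** We use the following result of Zlatoš [Zl, Theorem 1.3(iii) and Definition 1.4(b)], specialized to our $f$. For $T_1>T_i$ there is $L_1$ with this property. Suppose a solution of $T_t=T_{xx}+f(T)$ has data in $[T_+,T_b]$, equal to $T_+$ outside a compact set and at least $T_1$ on an interval of length $L_1$. Then, for some constants $x',x''$,
$$T-\big[T_*(x-ct-x')+T_*(-x-ct-x'')-T_b\big]\to0\quad\text{uniformly.}$$

**Lemma 7.1.** *Let $U^\sharp$ solve (2.1) with $\pi=0$ and data $(1,0,T_0,1)$. There are times $t_j\to\infty$ and positions $X_\pm^j\to\infty$ for which the decomposition (7.1) of $U^\sharp(t_j)$ satisfies*
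$$\|W\|_5+\|W^+\|_{6,\eta}+\|W^-\|_{6,\eta}\to0 .$$

**Proof.** We have $U^\sharp=(1,0,T,z)$ with $0\le z\le1$. The function $J=T+qz-T_b$ solves the heat equation with data $T_0-T_+\ge0$. Thus $J\to0$ in every $H^j$. Also $T$ is bounded, $0\le J\le T-T_+$, and

$$T_t=T_{xx}+f(T)+\alpha\varphi(T)J. \tag{7.3}$$

*Lower bound.* By comparison and the result just quoted, for some $x_0$,

$$T(x,t)\ge T_*(|x|-ct+x_0)-o(1). \tag{7.4}$$

Hence $\varphi(T)$ is bounded below on $|x|\le ct-C$ for large $t$. For small $\theta$, a multiple of $e^{\theta(x-ct)}+e^{\theta(-x-ct)}$ is a supersolution of the equation for $z$ in this region. Therefore

$$z\le Ce^{\theta(|x|-ct)}. \tag{7.5}$$

*Upper bound.* Put $\xi=x-ct$, $b=3c/4$ and $2\theta=cb-b^2$. The maximum principle gives $J\le Ce^{-2\theta t-b\xi}$. Consider
$$T^+=T_*(\xi-\psi)+Y,\qquad Y=e^{-\theta t-b(\xi-\psi)},\qquad \dot\psi=C_1e^{-\theta t}.$$
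Then
$$T^+_t-T^+_{xx}-f(T^+)=\dot\psi\,|T_*'|+(\theta+b\dot\psi)Y-\big[f(T^+)-f(T_*)\big].$$

The bracket is nonpositive when $|\xi-\psi|$ is large. Indeed, $f$ vanishes below $T_i$, decreases near $T_b$, and is nonpositive above $T_b$. For bounded $|\xi-\psi|$, the bracket is at most $\dot\psi|T_*'|$ if $C_1$ is large. If $\psi(0)$ is also large, then $\theta Y\ge\alpha\varphi(T)J$, and $T^+\ge T$ at $t=0$. So $T^+\ge T$ for all $t$. Since $\psi$ is bounded, reflection gives

$$0\le T-T_+\le C\min\big(1,e^{-b(|x|-ct)}\big). \tag{7.6}$$

By interior parabolic estimates, the bounds (7.5) and (7.6) extend to derivatives for $t\ge1$.

*Convergence.* In the frame $\xi$, put
$$I(t)=\int e^{c\xi}\Big(\tfrac12T_\xi^2-\int_{T_+}^Tf\Big)d\xi .$$
This is bounded, because $2b>c$. By (7.3),
$$\dot I\le-\tfrac12\int e^{c\xi}T_t^2+C\int e^{c\xi}J^2,$$
and the last integral is $O(e^{-c^2t/2})$. Hence $\int e^{c\xi}T_t^2\,d\xi$ is integrable in time. The same holds in the reflected frame. Choose $t_j\to\infty$ along which both integrals tend to zero.

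Along a subsequence, $T(\pm(\xi+ct_j),t_j)$ converge in $C^\infty_{\rm loc}$ to solutions of $T''+cT'+f(T)=0$. The limits are at most $T_b$. By (7.4) and (7.6), they tend to $T_b$ at $-\infty$ and to $T_+$ at $+\infty$. They lie on the same branch of the unstable manifold of $T_b$ as $T_*$, so they are translates $T_*(\xi-y_\pm)$. Take $X_\pm^j=ct_j+y_\pm$.

In the variables $(\rho,u,\Theta,z)$, we have
$$W=\big(0,\,0,\,J,\,z-z^0(\xi_+)-z^0(\xi_-)\big).$$
Local convergence, the bounds (7.5) and (7.6), and dominated convergence now give the lemma. ∎

**Persistence of the pattern.**

**Proposition 7.2.** *There is $\delta_0>0$ with the following property. Suppose that $\varepsilon>0$, $|\pi|\le\delta_0$, and the data have the form (7.1) with*
$$\|W\|_5+\|W^+\|_{6,\eta}+\|W^-\|_{6,\eta}+e^{-\eta X}\le\delta_0 .$$
*Then the solution is global and has the asymptotic behavior stated in Theorem 2.2.*

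**Proof.** Let the positions evolve by $\dot X_\pm=s-\ell(W^\pm)$. We work on a time interval on which $\|W\|_{W^{3,\infty}}$ and $\|W^\pm\|_{6,\eta}$ are below a small fixed threshold for (4.3). On this interval, $X(t)\ge X(0)+ct/2$.

*Step 1: the fronts.* Put $\Gamma=U_\natural-U_-+D_-$. Then $W^+$ solves (4.2) with the additional source
$$G=\mathcal N(\bar U+W+\Gamma)-\mathcal N(\bar U+W)-\Gamma_t,\qquad \bar U=\bar U(\xi_+).$$
By (7.2), $|\Gamma|_j\le C\min(1,e^{-3\eta x})$. The value of $G$ at $W=0$ therefore has $H^6_\eta$ norm at most $Ce^{-\eta X}$.

Every other term of $G$ contains a factor from $\Gamma$ and a factor from $W$. We have $|\Gamma|_j\le C\varepsilon+|D_-|_j$. Since $\xi_++\xi_-\le-2X$, we also have
$$e^{\eta\xi_+}|D_-|_j\le Ce^{\eta\xi_++2\eta\xi_-}\le Ce^{-2\eta X}e^{\eta\xi_-}.$$
The only term with too many derivatives on the density is $-\varepsilon\Gamma_u\partial_xW_\rho$, and we integrate it by parts.

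Put $\mathcal Z^2=\|W^+\|_{Z_\eta}^2+\|W^-\|_{Z_\eta}^2$. We have shown that
$$[G]_\eta\le C(\varepsilon+e^{-\eta X})\mathcal Z^2+Ce^{-\eta X}\mathcal Z+Ce^{-2\eta X}.$$
The same estimate holds for $W^-$, by reflection. Adding the two inequalities (4.3), we obtain
$$\tfrac d{dt}\big(\mathcal E_\eta(W^+)+\mathcal E_\eta(W^-)\big)+\tfrac14\mathcal Z^2\le Ce^{-2\eta X}.$$
Multiply by $e^{2\theta t}$, with $\theta$ small, and integrate. This gives

$$\|W^\pm(t)\|_{6,\eta}\le C\delta_0e^{-\theta t},\qquad \int\mathcal Z\,dt\le C\delta_0. \tag{7.7}$$

*Step 2: the source in the burned gas.* The function $B=U_\natural+W$ solves (5.1) with $K=1$ and
$$F=\mathcal N(B+D_++D_-)-\mathcal N(B)-\partial_t(D_++D_-).$$
Set $W=0$ and $\dot X_\pm=s$ for a moment. Each front is an exact solution, and $U_\natural$ is constant on $x\ge1$ and on $x\le-1$. So $|F|_5$ is then at most $C|D_-|_7$ for $x\ge1$, at most $C|D_+|_7$ for $x\le-1$, and at most the sum of the two in between. These bounds are all $O(e^{-3\eta(|x|+X)})$.

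Each remaining term of $F$ contains a factor from $D_\pm$, together with $\ell(W^\pm)$ or a factor from $W$. By (7.2), we get $\|F\|_5\le C(\mathcal Z+e^{-\eta X})$. Similarly, $\|F\|_1\le C(\|W^+\|_{6,\eta}+\|W^-\|_{6,\eta}+e^{-\eta X})$. Hence, by (7.7),

$$\sup_t\|F\|_\infty+\int\|F\|_5\,dt\le C\delta_0. \tag{7.8}$$

*Step 3: a second rescaling.* The ratio $u_-/\varepsilon$ is bounded but not small, so Proposition 5.2 does not yet apply. For $\Lambda\ge1$, put $x=\Lambda\hat x$ and $t=\Lambda^2\hat t$. This preserves the form of (5.1), with
$$\hat\varepsilon=\Lambda\varepsilon,\qquad K=\Lambda^2,\qquad \hat F=\Lambda^2F,\qquad a=u_-/\hat\varepsilon\le C/\Lambda .$$
Assume $\Lambda\delta_0\le1$. In the new variables, let $\tilde B$ be the rarefaction background and $w=B-\tilde B$.

At the initial time, $U_\natural-\tilde B$ has only a velocity component, namely $u_-(\chi(\Lambda\hat x)-\tanh(\hat x/l))$. Its squared $L^2$ norm is at most $Cu_-^2l=Ca$. Its derivatives have $L^2$ norm at most $C_\Lambda\varepsilon$. Proposition 5.2 and (7.8) therefore give, in the new variables,

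$$\sup\|w\|_5^2+\int\mathcal D_b\le C\Lambda^{-2/3}+C_\Lambda\delta_0, \tag{7.9}$$

with $C$ independent of $\Lambda$. In the variables $(x,t)$, we have $\|W\|_{W^{3,\infty}}\le C(\|w\|_5+\varepsilon)$.

Choose $\Lambda$ large, and then $\delta_0$ small. Then (7.7)–(7.9) strictly improve every smallness assumption used, including that of Proposition 5.2. So the solution is global.

As in Section 6, (7.9) implies $\|w\|_\infty\to0$. By Lemma 5.1, $B-U^r\to0$ uniformly; the similarity variable is unchanged by the rescaling. By (7.7), $X_\pm-st$ converge. Since $U=B+D_++D_-$, the proposition follows. ∎

**Proof of Theorem 2.2.** Fix $j$ so large that the norms in Lemma 7.1, together with $e^{-\eta X^j}$, have sum less than $\delta_0/2$.

On $[0,t_j]$, the function $U^\sharp-U_+$ and its derivatives have Gaussian decay. So $U^\sharp$ solves (2.1) up to a residual of size $O(|\pi|)$ in $H^6$ with weight $\cosh\eta x$. Estimate $U-U^\sharp$ in this norm, with the product rules of Lemma 4.1. The density transport term is integrated by parts, and the term $\varepsilon u_x$ in the density equation is absorbed by viscosity. The remaining linear terms are handled by Gronwall's inequality.

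It follows that, for small $\pi$ and small initial difference, $U$ exists on $[0,t_j]$. Moreover, $U(t_j)\to U^\sharp(t_j)$ in this norm as both tend to zero. By Proposition 3.4, the pattern $U_\natural+D_++D_-$ with fixed positions $X^j_\pm$ also converges in this norm as $\pi\to0$. Thus $U(t_j)$ satisfies the hypothesis of Proposition 7.2, which completes the proof. ∎

## References

[BNS] H. Berestycki, B. Nicolaenko and B. Scheurer, *Traveling wave solutions to combustion models and their singular limits*, SIAM J. Math. Anal. 16 (1985) 1207–1242.

[CF] R. Courant and K. O. Friedrichs, *Supersonic flow and shock waves*, Springer (1976).

[CMR] P. Colella, A. Majda and V. Roytburd, *Theoretical and numerical structure for reacting shock waves*, SIAM J. Sci. Stat. Comput. 7 (1986) 1059–1080.

[FD] W. Fickett and W. C. Davis, *Detonation*, University of California Press (1979).

[FM] P. C. Fife and J. B. McLeod, *The approach of solutions of nonlinear diffusion equations to travelling front solutions*, Arch. Rational Mech. Anal. 65 (1977) 335–361.

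[G] R. A. Gardner, *On the detonation of a combustible gas*, Trans. Amer. Math. Soc. 277 (1983) 431–468.

[GLS] A. Ghazaryan, Y. Latushkin and S. Schecter, *Stability of traveling waves for a class of reaction-diffusion systems that arise in chemical reaction models*, SIAM J. Math. Anal. 42 (2010) 2434–2472.

[GLY] A. Ghazaryan, Y. Latushkin and X. Yang, *Stability of a planar front in a multidimensional reaction-diffusion system*, arXiv:1707.00193.

[GS] I. Gasser and P. Szmolyan, *A geometric singular perturbation analysis of detonation and deflagration waves*, SIAM J. Math. Anal. 24 (1993) 968–986.

[He] D. Henry, *Geometric theory of semilinear parabolic equations*, Springer (1981).

[HHLZ] J. Hendricks, J. Humpherys, G. Lyng and K. Zumbrun, *Stability of viscous weak detonation waves for Majda's model*, arXiv:1307.4416.

[JLW] H. K. Jenssen, G. Lyng and M. Williams, *Equivalence of low-frequency stability conditions for multidimensional detonations in three models of combustion*, Indiana Univ. Math. J. 54 (2005) 1–64.

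[K] S. Kawashima, *Systems of a hyperbolic-parabolic composite type, with applications to the equations of magnetohydrodynamics*, thesis, Kyoto University (1983).

[Kap] T. Kapitula, *Multidimensional stability of planar travelling waves*, Trans. Amer. Math. Soc. 349 (1997) 257–269.

[KMN] S. Kawashima, A. Matsumura and K. Nishihara, *Asymptotic behavior of solutions for the equations of a viscous heat-conductive gas*, Proc. Japan Acad. Ser. A 62 (1986) 249–252.

[LRTZ] G. Lyng, M. Raoofi, B. Texier and K. Zumbrun, *Pointwise Green function bounds and stability of combustion waves*, J. Differential Equations 233 (2007) 654–698.

[LY] T.-P. Liu and S.-H. Yu, *Nonlinear stability of weak detonation waves for a combustion model*, Comm. Math. Phys. 204 (1999) 551–586.

[LZ1] G. Lyng and K. Zumbrun, *A stability index for detonation waves in Majda's model for reacting flow*, Physica D 194 (2004) 1–29; arXiv:math/0306239.

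[LZ2] G. Lyng and K. Zumbrun, *One-dimensional stability of viscous strong detonation waves*, Arch. Ration. Mech. Anal. 173 (2004) 213–277.

[M] A. Majda, *A qualitative model for dynamic combustion*, SIAM J. Appl. Math. 41 (1981) 70–93.

[MN] A. Matsumura and T. Nishida, *The initial value problem for the equations of motion of viscous and heat-conductive gases*, J. Math. Kyoto Univ. 20 (1980) 67–104.

[PW] R. L. Pego and M. I. Weinstein, *Asymptotic stability of solitary waves*, Comm. Math. Phys. 164 (1994) 305–349.

[Sat] D. H. Sattinger, *On the stability of waves of nonlinear parabolic systems*, Adv. Math. 22 (1976) 312–355.

[Siv] G. I. Sivashinsky, *Diffusional-thermal theory of cellular flames*, Combust. Sci. Tech. 15 (1977) 137–146.

[Sz] A. Szepessy, *Dynamics and stability of a weak detonation wave*, Comm. Math. Phys. 202 (1999) 547–569.

[TT] D. Tan and A. Tesei, *Nonlinear stability of strong detonation waves in gas dynamical combustion*, Nonlinearity 10 (1997) 355–376.

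[TZ] B. Texier and K. Zumbrun, *Transition to longitudinal instability of detonation waves is generically associated with Hopf bifurcation to time-periodic galloping solutions*, Comm. Math. Phys. 302 (2011) 1–51.

[W] D. H. Wagner, *The existence and behavior of viscous structure for plane detonation waves*, SIAM J. Math. Anal. 20 (1989) 1035–1054.

[Z] K. Zumbrun, *Stability of detonation profiles in the ZND limit*, Arch. Ration. Mech. Anal. 200 (2011) 141–182.

[Zl] A. Zlatoš, *Generalized traveling waves in disordered media: existence, uniqueness, and stability*, Arch. Ration. Mech. Anal. 208 (2013) 447–480; arXiv:0901.2369.
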